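\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Nm}{\mathrm N}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
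\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Serre's congruence subgroup conjecture]{On Serre's congruence subgroup conjecture for simple algebraic groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple simply connected algebraic group over a number field. We prove that the congruence kernel $C^{(S)}(G)$ is central and finite whenever $G$ has $S$-rank at least two and is isotropic at the nonarchimedean places of $S$. This is the higher rank part of Serre's conjecture, for all types and all number fields. The recently established Margulis--Platonov conjecture is used as an input. We show that a noncentral congruence kernel would force the units of many maximal tori to be local squares at many places. We then rule this out by counting pairs of involutions.
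\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, $G$ an absolutely almost simple simply connected $K$-group, and $S$ a set of places of $K$ that includes the archimedean ones. Put $\rk_S G=\sum_{v\in S}\rk_{K_v}G$ and assume that $\rk_S G>0$. The $S$-arithmetic subgroups define a topology on $G(K)$, with completion $\widehat G$. The $S$-congruence subgroups define a coarser one, whose completion is the group of $S$-adeles by strong approximation. This gives an exact sequence
\begin{equation}\tag{C}
1\to C^{(S)}(G)\longrightarrow \widehat G\stackrel{\pi}{\longrightarrow}G(\A(S))\to 1 .
\end{equation}
The profinite group $C=C^{(S)}(G)$ is the \emph{congruence kernel}, and the congruence subgroup problem asks for its computation. Let $\cA$ be the finite set of nonarchimedean places at which $G$ is anisotropic. The higher rank part of Serre's conjecture \cite{Se1} is the following statement.

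\begin{center}
\emph{If $\rk_S G\geqslant 2$ and $S\cap\cA=\varnothing$, then $C^{(S)}(G)$ is finite.}
\end{center}

The corresponding statement for the whole group $G(K)$ is the Margulis--Platonov conjecture:

\begin{center}
(MP)\quad\parbox[t]{12cm}{\emph{Every noncentral normal subgroup of $G(K)$ is the preimage of an open normal subgroup of $\prod_{v\in\cA}G(K_v)$.}}
\end{center}

\noindent It has long been known for most types (see \cite[Ch.~IX]{PlR} and \cite[\S1]{PR}), and it is proved for all $G$ over number fields in the recent preprint \cite{OAI}. We use (MP) as a black box. A reader who prefers not to rely on that preprint should add (MP) to the hypotheses below. It is needed for $G$ itself and, if $G$ is not simply laced, for its subgroups generated by long roots. Given (MP), a central congruence kernel is finite and dual to the metaplectic kernel $M(S,G)$ computed in \cite{PR1}; see \cite[\S3]{PR2}.

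After the work of Bass, Milnor and Serre \cite{BMS}, \cite{Se1}, centrality was proved for all $K$-isotropic groups of higher rank by Raghunathan \cite{Ra1}, \cite{Ra2}. Kneser \cite{Kn}, Rapinchuk \cite{R1} and Tomanov \cite{To} treated many anisotropic groups, using their supply of semisimple $K$-subgroups. These results leave out the anisotropic inner and outer forms of type $\mathsf A_n$ attached to division algebras, as well as anisotropic triality forms of $\mathsf D_4$ and forms of $\mathsf E_6$; see \cite{PR2}, \cite{R2}. Results valid for all types have required $S$ to be infinite. Prasad and Rapinchuk \cite{PR} proved that $C$ is trivial when $S$ almost contains a suitable generalized arithmetic progression, and Rapinchuk \cite{R2} extended this to suitable sets of positive density. We prove the conjecture itself.

\begin{thmA}
Let $G$ be an absolutely almost simple simply connected algebraic group over a number field $K$. Let $S$ be a set of places containing the archimedean ones, such that $S\cap\cA=\varnothing$ and $\rk_S G\geqslant2$. Then $C^{(S)}(G)$ is central in $\widehat G$. Consequently it is finite, and dual to $M(S,G)$.
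\end{thmA}

Combining this with \cite{PR1} and with Margulis' arithmeticity theorem \cite{Ma}, we obtain the following.

\begin{corB}
$(i)$ If the set $S$ in Theorem A contains a nonarchimedean place, then every $S$-arithmetic subgroup of $G(K)$ is a congruence subgroup.

$(ii)$ Every irreducible lattice in a connected linear semisimple Lie group of real rank $\geqslant2$ without compact factors has finite congruence kernel.
\end{corB}

In \cite[Theorem 3.1]{PR}, centrality is derived from the fact that rational elements have large centralizers in $\widehat G$. When $S$ is finite, the evident part of the centralizer of a regular element $t$ is the group of $S$-units of the torus containing $t$. In higher rank this group contains a unit independent of $t$. The difficulty is that one knows nothing about the residues of that unit. We control them on average.

In \S\S2--3 we turn the criterion of \cite{PR} into a statistical one (Theorem \ref{T:crit}). Suppose that $C$ is not central. Then there are arbitrarily large finite sets of places $V$ with the following property: for a proportion of the conjugacy classes that is bounded below independently of $V$, the units are squares at every place of $V$. In \S4 we exclude this for type $\mathsf A_1$ by genus theory and a sieve, and we reduce Theorem A to simply laced groups. For the remaining groups, a unit modulo squares gives a pair of Chevalley involutions (\S5). Counting such pairs shows that the proportion in question decays exponentially with $|V|$ (Theorem \ref{T:count}).

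The study of $2$-Selmer groups by counting orbits is due to Bhargava \cite{Bh}; see also \cite{HSV}. Our pairs of involutions are a multiplicative version of the representations used by Thorne \cite{Th}. The closest earlier count is that of Shankar, Siad and Swaminathan \cite{SSS} for cubic fields generated by a unit; work on higher degrees is announced in \cite{Ta}. Our treatment of square factors of the discriminant follows an idea of Bhargava, Shankar and Wang \cite{BSW} (see also \cite{Ol}), and the determinant of the map $\varphi_F$ of \S5 plays the role of their $Q$-invariant. We estimate the cusp uniformly for all types, by means of Proposition \ref{P:lattice}. Function fields and the rank one part of Serre's conjecture are not addressed here.

\section{Preliminaries on the congruence kernel}

By Raghunathan's theorem we may assume that $G$ is $K$-anisotropic. If $S$ is infinite, choose a finite $S'\subset S$ that satisfies the hypotheses and contains a nonarchimedean place. Theorem A for $S'$ and \cite{PR1} show that $C^{(S')}(G)$ is trivial, and this group maps onto $C^{(S)}(G)$ \cite[Lemma 6.2]{Ra1}. So \emph{from now on $G$ is $K$-anisotropic and $S$ is finite}.

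We write $r$, $W$ and $Z$ for the absolute rank, the Weyl group and the center of $G$. For a finite place $v$, the residue field has $q_v$ elements and characteristic $p_v$. Let $\chi\colon G\to\fB$ be the adjoint quotient. The fundamental characters identify $\fB$ with a product of Weil restrictions of affine lines \cite{St}. The discriminant $\Delta$ on $\fB$ is given on a maximal torus by $\prod_\alpha(\alpha(t)-1)$. A point $b$ with $\Delta(b)\ne0$ determines a torus $T_b$, canonically isomorphic to the centralizer of any point of $\chi^{-1}(b)$. An element of a profinite group has a \emph{$2$-part}, namely its pro-$2$ component in the closed subgroup it generates.

Let $D\subset C$ be a closed normal subgroup of $\widehat G$, and put $F=C/D$. The group $G(\A(S))$ acts on the conjugacy classes of $F$, and it acts with open stabilizers on the irreducible characters. Let $\mathfrak Z(F)$ be the set of $v\notin S\cup\cA$ such that every element of $G(K_v)$ has a lift centralizing $F$. We need two results of Prasad and Rapinchuk.

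\smallskip
\noindent (a) \emph{If $v\notin S\cup\cA$ and $G(K_v)$ fixes every conjugacy class of $F$, then $v\in\mathfrak Z(F)$} \cite[Proposition 2.2]{PR}.

\noindent (b) \emph{If $\mathfrak Z(F)$ contains all but finitely many of the places that split completely in some finite Galois extension of $K$, then $F$ is central in $\widehat G/D$} \cite[Proposition 2.5 and Theorem B]{PR}.
\smallskip

We also recall that for $v\notin S\cup\cA$ the group $G(K_v)$ is simple modulo its center, and its proper open subgroups are compact \cite{Pr}.

\begin{lemma}\label{L:char}
Assume that $C$ is not central. Then $C$ has an irreducible character $\xi$ such that the set
$$\cN=\{v\notin S\cup\cA \mid \text{the $G(K_v)$-orbit of $\xi$ is infinite}\}$$
contains infinitely many places that split completely in any given finite Galois extension of $K$.
\end{lemma}

\begin{proof}
Suppose that $\xi$ does not have this property, and let $D$ be the intersection of the kernels of its conjugates. If $v\notin\cN\cup S\cup\cA$, then $G(K_v)$ fixes $\xi$. Being normal in $G(\A(S))$, it fixes all conjugates of $\xi$. Every irreducible character of $F=C/D$ occurs in a product of these conjugates. Its $G(K_v)$-orbit is therefore finite, hence trivial. By (a) and (b), $F$ is central. If this happened for every $\xi$, then $C$ would be central.
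\end{proof}

The next lemma is a variant of the Borel density theorem for invariant random subgroups (cf.\ \cite{GL}).

\begin{lemma}\label{L:free}
Let $V$ be a finite set of places outside $S\cup\cA$. Let $G_V=\prod_{v\in V}G(K_v)$ act continuously on a compact metrizable space, preserving a probability measure $\mu$. If $g\in G_V$ has noncentral component $g_v$, then almost every fixed point of $g$ is fixed by $G(K_v)$.
\end{lemma}

\begin{proof}
Let $E$ be the fixed set of $g$. For $x\in E$ put $A_x=\{h\in G(K_v)\mid h^{-1}x\in E\}$, and let $E_0$ be the set of $x\in E$ for which $A_x$ is null. By Fubini's theorem the continuous function $h\mapsto\mu(E_0\cap hE_0)$ has integral zero. Hence $\mu(E_0)=0$.

Let $x\in E\setminus E_0$. For $h\in A_x$, the element $[h,g_v]=hgh^{-1}g^{-1}$ fixes $x$. For suitable $k$ and signs, the morphism $G^k\to G$, $(h_i)\mapsto\prod[h_i,g_v]^{\pm1}$, is dominant. It is then submersive off a null set. So the stabilizer of $x$ in $G(K_v)$ has positive measure, and is open. There are only countably many proper open subgroups, and each has infinitely many conjugates. Since $\mu$ is invariant, the points having such a stabilizer form a null set.
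\end{proof}

Fix a compact open subgroup $U=\prod_{w\notin S}U_w$ of $G(\A(S))$. If $C$ is not central, we fix $\xi$ as in Lemma \ref{L:char} and choose $U$ inside its stabilizer. Put $\Gamma=G(K)\cap U$, so that $\widehat\Gamma=\pi^{-1}(U)$.

\begin{defin}
An \emph{auxiliary set} is a finite set $V$ of odd places outside $S$, with $\sum_{v\in V}1/p_v\leqslant1$, such that $G$ is split over $\cO_v$ and $U_v=G(\cO_v)$ for $v\in V$. An element $t\in\widehat\Gamma$ is \emph{$V$-narrow} if, for every $y\in\widehat\Gamma$ commuting with $t$ and every $v\in V$, the $2$-part of $\pi(y)_v$ lies in $Z$.
\end{defin}

For $v\in V$ fix a split maximal $\cO_v$-torus $T_v$. A \emph{window} for $V$ is a choice of nonempty compact open sets $\omega_v\subset T_v(\cO_v)$, consisting of regular elements $\equiv1 \pmod v$, on which $\chi$ is injective and $|\Delta\circ\chi|_v$ is constant. We then write $\cU_v$ for the set of $U_v$-conjugates of $\omega_v$, and put
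$$\cU=\{u\in U\mid u_v\in\cU_v\text{ for }v\in V\},\qquad \cV_v=\chi(\omega_v),\qquad\cV=\prod_{v\in V}\cV_v .$$

\begin{prop}\label{P:narrow}
Assume that $C$ is not central. There is $c_0>0$ such that every auxiliary set $V\subset\cN$ has a window for which the $V$-narrow elements of $\pi^{-1}(\cU)$ form an open subset of relative measure $\geqslant c_0$.
\end{prop}

\begin{proof}
Let $\psi$ be an irreducible character of $\widehat\Gamma$ lying over $\xi$. Its restriction to $C$ is a multiple of $\xi$. Put $2c_0=[\widehat\Gamma:\ker\psi]^{-1}$.

Let $\cK$ be the kernel of $\widehat\Gamma\to G_V$. The group $G_V$ acts on the space of conjugacy classes of $\cK$, preserving the image of Haar measure. Let $v\in V$ and $f=\psi|\cK$. Infinitely many $G(K_v)$-translates $f_1,f_2,\dots$ of $f$ lie in distinct $C$-isotypic subspaces of $L^2(\cK)$. Therefore $(f_1+\dots+f_k)/k\to0$ in $L^2$. On the classes fixed by $G(K_v)$ these averages are equal to $f$. So $f$ vanishes almost everywhere on those classes. But $f$ does not vanish on $\ker\psi$.

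Let $\Xi$ be the finite set of noncentral elements of $2$-power order in $T_V=\prod_{v\in V}T_v(\cO_v)$. Let $\mathcal R$ be the compact set of those $t\in\widehat\Gamma$ with $\pi(t)_V\in T_V$ that commute with some $y\in\widehat\Gamma$ satisfying $\pi(y)_V\in\Xi$. The class of an element of $\mathcal R\cap\cK$ is fixed by an element of $\Xi$. By Lemma \ref{L:free} and the preceding paragraph, $\mathcal R\cap\cK\cap\ker\psi$ is null in $\cK$.

Consider the measure of the complement of $\mathcal R$ in the $\cK$-coset over $s\in T_V$. It is a lower semicontinuous function of $s$, and it is $\geqslant2c_0$ at $s=1$. Choose a window so close to $1$ that this function is $\geqslant c_0$ on $\prod\omega_v$. The centralizer in $U_v$ of a point of $\omega_v$ is $T_v(\cO_v)$, in which pro-$2$ elements have finite order. Hence over $\prod\omega_v$ the elements that are not narrow are exactly those of $\mathcal R$. Conjugating by the compact group $\widehat\Gamma$ completes the proof.
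\end{proof}

\section{A criterion for centrality}

For $v\in S$ choose a maximal $K_v$-torus $T_v$ containing a maximal split torus, a regular element $s_v\in T_v(K_v)$, and a compact neighborhood $\omega_v$ of $s_v$ in $T_v(K_v)$ consisting of regular elements. Fix $v_0\in S$ such that $T_{v_0}$ has a nontrivial $K_{v_0}$-cocharacter $\nu$, and fix $\varpi\in K_{v_0}$ with $|\varpi|>1$. For an integer $n\to\infty$ put
$$a=\nu(\varpi)^{4n},\qquad X=\prod_\alpha\max(1,|\alpha(a)|)^{1/2}.$$
Here $\alpha$ runs over the absolute roots, and absolute values are normalized.

Let $\cB$ be the set of $b\in\fB(K)$ that satisfy the following conditions. Outside $S$, the point $b$ is integral. At $v\in S\setminus\{v_0\}$, it lies in a fixed ball containing $\chi(\omega_v)$. At $v_0$, each coordinate is bounded by a large constant times the largest absolute value of an eigenvalue of $a$ in the corresponding fundamental representation. Given a window, put
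$$\cB(\cV)=\cB\cap\cV,\qquad \cB^*(\cV)=\cB(\cV)\cap\chi\Big(a\prod_{v\in S}\omega_v\Big).$$
For $b\in\cB^*(\cV)\cap\chi(G(K))$ the torus $T_b$ is $K$-anisotropic. By Dirichlet's theorem, its group of $S$-units has rank $\rk_SG\geqslant2$.

The box at $v_0$ has volume $\asymp X$, and each of its sides is at least a fixed positive power of $X$. So $\cB$ is the set of points of a $\Z$-lattice in a convex body, and the lattice has a basis of vectors of size $O(X^{-2\kappa})$ relative to the body, for some $\kappa>0$. It follows that $|\cB(\cV)|\asymp X\vol(\cV)$. It also follows that, for an ideal $\mathfrak q$ prime to $S\cup V$ with $\Nm\mathfrak q\leqslant X^\kappa$,
\begin{equation}\label{E:equi}
\text{each class mod $\mathfrak q$ contains a proportion }\ \Nm\mathfrak q^{-r}\big(1+O_{\cV}(X^{-\kappa})\big)\ \text{ of }\cB(\cV).
\end{equation}

The \emph{density} of a property of $b$ is the upper limit, as $n\to\infty$, of the proportion of $\cB(\cV)$ having it. By (\ref{E:equi}) and \cite[Theorem 3.6.2]{Se2}, thin sets in the sense of Hilbert's irreducibility theorem have density zero. \emph{Implied constants are independent of $V$ and of the window unless this is indicated, but $n$ is always large in terms of them.}

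\begin{thm}\label{T:crit}
Assume that $C$ is not central. There is $c>0$ such that every auxiliary set $V\subset\cN$ has a window with the following property. For all large $n$, at least $c\,|\cB(\cV)|$ points of $\cB^*(\cV)$ have the form $\chi(t)$ with $t\in\Gamma$ a $V$-narrow element.
\end{thm}

To pass from elements to their images under $\chi$, we need to bound class numbers in mean square. We use two standard estimates. For much more precise versions of the first, see \cite{CLZ}.

\begin{lemma}\label{L:artin}
Let $\rho$ be a rational Artin representation of $K$ without invariant vectors, of bounded dimension. Suppose that its splitting field $P$ has discriminant $D^{O(1)}$, where $D\geqslant2$. Then
$$\sum_{D<q_w\leqslant z}\operatorname{tr}\rho(\mathrm{Fr}_w)/q_w\leqslant O(1)\quad\text{for all } z\geqslant D.$$
In particular, $L(1,\rho)\ll\exp\big(\sum_{q_w\leqslant D}\operatorname{tr}\rho(\mathrm{Fr}_w)/q_w\big)$.
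\end{lemma}

\begin{proof}
The sum over $q_w\leqslant z$ equals $\log L(1+1/\log z,\rho)+O(1)$. So it suffices to show that $L'/L(s,\rho)\geqslant-O(\log D)$ for $1<s\leqslant1+1/\log D$. By Artin induction, $\log L(s,\rho)=\sum n_F\log\zeta_F(s)$, where $F$ runs over subfields of $P$, the $n_F$ are bounded, and $\sum n_F=0$. In our range
$$\zeta_F'/\zeta_F(s)=-1/(s-1)+\operatorname{ord}_\beta\zeta_F/(s-\beta)+O(\log D),$$
where $\beta$ is the possible exceptional zero of $\zeta_P$. This zero is simple, so $\operatorname{ord}_\beta L(s,\rho)\geqslant0$ by \cite[Theorem 3]{Sta}.
\end{proof}

\begin{lemma}\label{L:moment}
Consider a finite set whose residues are distributed as in {\rm(\ref{E:equi})}. For primes $p\leqslant X$ let $a_p$ be a real function of the residue mod $p$. Assume that $|a_p|\leqslant A$ and that $a_p$ has mean $O(p^{-1/2})$ over all residues. Then the mean of $\exp(2\sum a_p/p)$ over the set is bounded.
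\end{lemma}

\begin{proof}
The primes up to a small multiple of $\log X$ are jointly equidistributed. They contribute $\ll\prod(1+O(p^{-3/2}))$ to the mean. Put $R=2A+1$. The further primes up to $(\log X)^R$, and the primes above a small power of $X$, contribute $O(1)$ to $\sum a_p/p$ at every point. The sum over the remaining primes has mean square $O((\log X)^{-R})$. It therefore exceeds $1$ only on a proportion $O((\log X)^{-R})$ of the set. There we use the trivial bound $\exp(2\sum a_p/p)\ll(\log X)^{2A}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:crit}]
Take the window given by Proposition \ref{P:narrow}. In $G(K_{v_0})$, let $M$ be the centralizer of $\nu$, and let $N^+$ and $N^-$ be the unipotent subgroups expanded and contracted by $a$. Given neighborhoods $N_0^\pm$, $M_0$ of $1$ in these groups, there is a neighborhood $\Omega$ of $1$ such that
\begin{equation}\label{E:chart}
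\Omega a\Omega\subset N_0^-\cdot aM_0\cdot N_0^+\quad\text{for all }n.
\end{equation}
To see this, move the $N^+$-factors across $a$ to the right and the $N^-$-factors to the left.

In the coordinates $u^-\cdot am\cdot u^+$, the map $(u^-,m,u^+)\mapsto u^-u^+(am)(u^-u^+)^{-1}$ converges with its derivatives, as $n\to\infty$, to a local isomorphism near $(1,s_{v_0},1)$. Put $s=(s_v)\in G_S$. By the inverse function theorem, there is a symmetric neighborhood $\Omega$ of $1$ in $G_S$ such that every element of $\Omega as\Omega$ is conjugate into $a\prod_{v\in S}\omega_v$ by an element of a fixed compact set.

Let $\Gamma'\subset\Gamma$ be normal of finite index. By strong approximation, and because $S\cap\cA=\varnothing$, the group $G(K_{v_0})$ is ergodic on $\Gamma'\backslash G_S$. It is then mixing by the Howe--Moore theorem. So for each coset of $\Gamma'$, the sum of $\vol(t\Omega\cap\Omega as)$ over $t$ in the coset tends to $\vol(\Omega)^2/\vol(\Gamma'\backslash G_S)$. Each term is $O(X^{-2})$, and vanishes unless $t\in\Omega as\Omega$. Approximating the open set of Proposition \ref{P:narrow} from inside by cosets, we obtain
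\begin{equation}\label{E:lower}
\#\{t\in\Gamma\cap\cU\cap\Omega as\Omega\mid t\text{ is $V$-narrow}\}\gg X^2\vol(\cU).
\end{equation}

Let $\wt(b)$ be the number of all $t\in\Gamma\cap\cU\cap\Omega as\Omega$ with $\chi(t)=b$. Let $\mathcal D=\prod\mathcal D_w\subset G(\A)$ be the product of $\cU$ with the set of $\Omega$-conjugates of $\Omega as\Omega$. Dividing an invariant gauge form of $G$ by one of $\fB$ gives a gauge form on $\chi^{-1}(b)$. Let $\mu_w(b)$ be the volume of $\chi^{-1}(b)\cap\mathcal D_w$. Then
$$\wt(b)\ll\int_{G(K)\backslash G(\A)}\ \sum_{\chi(t)=b}1_{\mathcal D}(g^{-1}tg)\,dg\ll L(1,T_b)\prod_w\frac{\mu_w(b)}{L_w(1,T_b)}.$$
Here $L(s,T_b)$ is the Artin $L$-function of the character lattice, with $L_w=1$ at archimedean $w$. The second inequality follows by unfolding. Indeed, the Tamagawa number of $T_b$, multiplied by the number of rational classes in an adelic class, is bounded in terms of $r$ by Ono's formula \cite{On}.

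We now estimate the local factors. The Weyl integration formula gives $\prod_{v\in S}\mu_v(b)\ll X$. It also shows that $\prod_{v\in V}\mu_v(b)$ is constant on $\cV$, with value $\asymp\vol(\cU)/\vol(\cV)$. At any other place of good reduction where $\Delta(b)$ is a unit, we have $\mu_w(b)\leqslant L_w(1,T_b)$.

For the remaining places we use that $\chi$ is flat, with reduced fibers having rational singularities \cite{St}, \cite{He}. For such a morphism over $\Q$, the normalized number of points of a fiber modulo $p^k$ is bounded, and differs from the normalized number modulo $p$ by $O(1/p)$, uniformly in $k$ and in the fiber \cite[Theorem A]{CGH}. We apply this to the Weil restriction of $\chi$. Over a finite field, a fiber of $\chi$ is one geometric conjugacy class up to a subset of lower dimension. We get $\mu_w(b)\leqslant1+O(1/p_w)$ for all $w\notin S\cup V$.

Put $a_p=0$ if $p$ is one of finitely many bad primes or lies below $S\cup V$. Otherwise let $a_p(b)$ be a large constant if $\Delta(b)$ is not prime to $p$. In the remaining case let $a_p(b)$ be the sum, over the places with $q_w=p$, of the traces of Frobenius on the character lattice of $T_b$. The geometric monodromy group $W$ has no invariants in this lattice. So Chebotarev's theorem over finite fields shows that $a_p$ has mean $O(p^{-1/2})$. Lemma \ref{L:artin} gives
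$$\wt(b)\ll X\,\frac{\vol(\cU)}{\vol(\cV)}\,\exp\Big(\sum_{p\leqslant X}a_p(b)/p\Big).$$
By Lemma \ref{L:moment}, $\sum_b\wt(b)^2\ll X^3\vol(\cU)^2/\vol(\cV)$. By the Cauchy--Schwarz inequality, the elements counted in (\ref{E:lower}) have $\gg X\vol(\cV)$ distinct images under $\chi$.
\end{proof}

\section{First applications: type $\mathsf A_1$ and reduction to simply laced groups}

\begin{prop}\label{P:A1}
Theorem A holds for groups of type $\mathsf A_1$.
\end{prop}

\begin{proof}
Here $G$ is the norm one group of a quaternion algebra, and $b=\chi(t)$ is the reduced trace. Put $m=[K:\Q]$. Since we are counting points of fractional ideals of $K$ in boxes, (\ref{E:equi}) holds for all $\Nm\mathfrak q\leqslant X$, with relative error $O_{\cV}((\Nm\mathfrak q/X)^{1/m})$. This suffices for the applications of the upper bound sieve \cite{HR} below.

Suppose that $C$ is not central, and let $c$ be as in Theorem \ref{T:crit}. Choose a finite set $\Sigma$ of places outside $S$, containing the even and the bad ones, and an integer $k$, such that the condition
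\begin{equation}\label{E:sqfree}
w(b^2-4)\leqslant k\ \text{ for }w\in\Sigma,\qquad w(b^2-4)\leqslant1\ \text{ for }w\notin S\cup\Sigma\cup V
\end{equation}
fails with density $<c/4$. This is possible because $w^2\mid b\pm2$ forces $q_w\ll X^{1/2}$. We assume (\ref{E:sqfree}) from now on. By a divisor of $b\pm2$ we mean an ideal divisor prime to $S\cup\Sigma\cup V$.

\smallskip
\emph{Step 1. As $\delta\to0$, the density of those $b$ for which $b+2$ has a divisor of norm in $[X^{1/2-\delta},X^{1/2+\delta}]$ tends to $0$.} The argument goes back to Erd\H os \cite{Er}. Put $z=X^\delta$, and let $\ell(\cdot)$ count the prime divisors of norm in $(z,X^{1/(10m)}]$. By the inequalities of Markov and Chebyshev, we may assume that the $z$-smooth part of $b+2$ has norm $\leqslant X^{\delta^{0.9}}$ and that $\ell(b+2)\leqslant1.1\log(1/\delta)$. Then $2^{-\ell(b+2)}\geqslant\delta^{0.77}$. Moreover, $b+2$ has a divisor $\fd$ free of primes of norm $\leqslant z$, with $|\log\Nm\fd/\log X-1/2|\leqslant2\delta^{0.9}$.

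Sieve by a random half of the primes counted by $\ell$, and average. This gives
$$\sum_{b:\ \fd\mid b+2}2^{-\ell(b+2)}\ll|\cB(\cV)|\,\frac{2^{-\ell(\fd)}}{\Nm\fd}\,\delta^{1/2},\qquad \sum_\fd\frac{2^{-\ell(\fd)}}{\Nm\fd}\ll\frac{\delta^{0.9}\log X}{\log z}\,\delta^{1/2}=\delta^{0.4}.$$
So the remaining $b$ have density $O(\delta^{0.13})$, which proves the claim.

Now put $z=X^{\delta^2}$. By Markov's inequality, the $z$-smooth part of $b^2-4$ has norm $>X^{\delta/4}$ with density $O(\delta)$. Fix a small $\delta$ such that these $b$, together with those of Step 1, have density $<c/4$, and discard them all.

\smallskip
\emph{Step 2. Units.} Let $t\in\Gamma$ be $V$-narrow with trace $b$. Let $E$ be the group of $S$-units of norm one in $K(t)$. By (\ref{E:sqfree}), the order $\cO_w[t]$ is maximal for $w\notin S\cup\Sigma\cup V$. So $E\subset U_w$ for these $w$, and the same holds for $w\in V$. For $w\in\Sigma$, the element $t$ lies in a fixed compact set of regular elements. Hence $E^e\subset\Gamma$ for an integer $e$ independent of $t$ and $V$. By Lemma \ref{L:char} we can choose $V\subset\cN$, of any size, with $q_v\equiv1\pmod{4e}$ for $v\in V$. Since $t$ is narrow, every element of $E$ is then a square in $T_b(K_v)$ for all $v\in V$.

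Writing $\lambda=y/\bar y$ and $d=y\bar y$ embeds $T_b(K)/T_b(K)^2$ in $K^\times/K^{\times2}$. The image of $\pm t$ is $2\pm b$. As $E$ has rank $\geqslant2$, we can take $\lambda\in E\setminus\langle-1,t\rangle E^2$. Then $d$ is not a square in $K$, it is a square at each $v\in V$, and it is a norm from $K(\sqrt{b^2-4})$.

Let $\fd$ be the product of the primes outside $S\cup\Sigma$ at which $d$ has odd valuation. Since $\lambda$ is a unit, $\fd=\fd_+\fd_-$ with $\fd_\pm\mid b\pm2$. Multiplying $\lambda$ by $\pm t$ replaces $\fd_\pm$ by the complementary divisor. So we may assume that $\Nm\fd_\pm\ll X^{1/2}$, and then $\Nm\fd\ll X^{1-\delta}$ by Step 1. We represent the class of $d$ by an integer of $K$ all of whose conjugates are $\ll(\Nm\fd)^{1/m}$.

\smallskip
\emph{Step 3. Counting.} Fix $d$, and let $\fd'$ be the $z$-smooth part of $\fd$, so that $\Nm\fd'\leqslant X^{\delta/4}$. All the Hilbert symbols $(d,b^2-4)_w$ are trivial. For $w\mid\fd'$, this confines $b$ to $q_w-1$ classes modulo $w^2$. At each of the at most $\delta^{-2}$ other primes of $\fd$, we have $b\equiv\pm2$. If $w\notin S\cup\Sigma\cup V$ and $d$ is a nonresidue mod $w$, then $b\not\equiv\pm2\pmod w$. Sieving by the last condition for $q_w\leqslant z$, we find that the proportion of $b$ that give rise to $d$ is
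$$\ll_\delta\frac1{\Nm\fd\,\log X}\exp\Big(\sum_{p\leqslant z}a_p(d)/p\Big),\qquad a_p(d)=\sum_{q_w=p}\Big(\frac dw\Big),$$
where the symbol is taken to be $1$ if $w\mid2d$.

Sum over the $d$ with $\Nm\fd\asymp D$. Since $d$ is not a square, Lemma \ref{L:artin} allows us to replace $z$ by $\min(z,D)$. These $d$ lie in a box of $O(D)$ integers. The proportion of the box consisting of squares modulo all $v\in V$ is at most $(2/3)^{|V|}+o(1)$ as $D\to\infty$. By the Cauchy--Schwarz inequality and Lemma \ref{L:moment} for this box, the sum is $\ll_\delta((2/3)^{|V|/2}+o(1))/\log X$. There are $O(\log X)$ dyadic ranges for $D$. Hence $c/2\ll_\delta(2/3)^{|V|/2}$, which is false for large $V$.
\end{proof}

\begin{prop}\label{P:laced}
If Theorem A holds for simply laced groups over all number fields, then it holds in general.
\end{prop}

\begin{proof}
Suppose that $G$ has two root lengths and that $C$ is not central. Take $V=\{v\}\subset\cN$ with $q_v\equiv1\pmod4$. By Theorem \ref{T:crit} and Hilbert irreducibility, there is a $V$-narrow $t\in\Gamma$ with $\chi(t)\in\cB^*(\cV)$ such that the Galois group of $T=Z_G(t)$ contains $W$.

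The long root subgroups relative to $T$ generate a simply connected $K$-subgroup $M\supset T$. It is almost $K$-simple, because $W$ is transitive on the long roots. So $M=\mathrm R_{K'/K}M'$ with $M'$ absolutely almost simple and simply laced. Let $S'$ consist of the places of $K'$ above $S$, except the nonarchimedean ones at which $M'$ is anisotropic. Omitting those places does not change the arithmetic topology. We have $\rk_{S'}M'\geqslant\rk_ST\geqslant2$, so the congruence kernel of $M'$ is central in the completion $\widehat M$.

Let $y_v\in T(K_v)$ be a noncentral element of order $4$, and lift it to $y\in\widehat M$. In a central extension, commutators of lifts give a bimultiplicative pairing between commuting subgroups. The group $M(K_v)$ is perfect, so it pairs trivially with the components of $t$ away from $v$. The component $t_v$ lies in a pro-$p_v$ subgroup of $T(K_v)$, so it pairs trivially with $y_v$. Thus $y$ commutes with $t$. Its image under $\widehat M\to\widehat G$ shows that $t$ is not narrow, a contradiction.
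\end{proof}

\section{Units in maximal tori and pairs of involutions}

\emph{From now on $G$ is simply laced and $r\geqslant2$.} Let $H$ be the split pinned simply connected group of the same type. Let $\theta$ be its involution that exchanges $e_\alpha$ and $f_\alpha$ for all simple roots $\alpha$. It inverts the standard maximal torus $T_H$ and commutes with the diagram automorphisms. Under our assumptions $H^\theta$ is connected and \emph{semisimple}, of dimension $(\dim H-r)/2$.

Let $\mathcal P$ be the $H$-conjugacy class of $\theta$ in $H\rtimes\langle\theta\rangle$. It is stable under multiplication by $Z$. Put
$$\cX=(\mathcal P\times\mathcal P)/Z,\qquad L=H\times H,$$
where $Z$ acts diagonally by multiplication. For $x=(\theta_1,\theta_2)\in\cX$ put $t_x=\theta_1\theta_2\in H$ and $\chi(x)=\chi(t_x)$. The group $L$ acts transitively on $\cX$. The stabilizers have $|Z|$ components, and identity component isomorphic to $H^\theta\times H^\theta$. The action of the diagonal subgroup $H$ factors through $H^\ad$.

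Divide the simple roots into two sets $\Pi_1$, $\Pi_2$, each consisting of mutually orthogonal roots. Let $t_i$ be the product over $\alpha\in\Pi_i$ of the elements $\left(\begin{smallmatrix}c_\alpha&-1\\1&0\end{smallmatrix}\right)$ of the corresponding copies of $\mathrm{SL}_2$. Then $\theta(t_i)=t_i^{-1}$. The matrices in $\mathrm{SL}_2$ inverted by $\theta$ form an irreducible variety containing $1$, so $t_1\theta$ and $\theta t_2$ lie in $\mathcal P$. By \cite[Theorem 7.9]{St}, the element $t_1t_2$ is regular and $(c_\alpha)\mapsto\chi(t_1t_2)$ is an isomorphism. We obtain a section
$$\varepsilon\colon\fB\to\cX,\qquad\varepsilon(\chi(t_1t_2))=(t_1\theta,\theta t_2).$$

We next define $K$-structures. A diagram automorphism $\sigma$ that preserves each $\Pi_i$ acts on $H$, $L$ and $\cX$ in the obvious way. If $\sigma$ exchanges $\Pi_1$ and $\Pi_2$, which happens only in type $\mathsf A_{2k}$, we let it act on $H$ by $\sigma\theta$. On $L$ and $\cX$ it then acts by $\sigma\theta$ followed by the interchange of the two factors. Both $\chi$ and $\varepsilon$ are equivariant. We twist by the Galois action on the Dynkin diagram of $G$, and keep the same letters for the twisted objects. Then $\chi\colon\cX\to\fB$ and $\varepsilon$ are defined over $K$, and $H$ and $L$ are quasi-split. In type ${}^2\mathsf A_{2k}$ the group $H$ is an inner form of $\mathrm{SL}_{2k+1}$ split by a quadratic extension, hence is split, and $L$ is its Weil restriction from that extension.

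Let $J\to\fB$ be the centralizer of $t_{\varepsilon(b)}$ in $H^\ad$. This is a smooth commutative group scheme. We give it the $K$-structure coming from the embedding $y\mapsto(y,y^{-1})$ in $L^\ad$. Then $J_b=T_b^\ad$ when $\Delta(b)\ne0$, and the inclusion $J_b[2]\subset H^\ad$ is defined over $K$. We denote by $t$ the canonical element of $J_b$.

\begin{lemma}\label{L:basic}
$(i)$ If $\Delta(\chi(x))\neq0$, then $\theta_1$ and $\theta_2$ invert the torus $Z_H(t_x)$. The points of $\cX$ over $b=\chi(x)$ form one geometric $H^\ad$-orbit, with stabilizer $J_b[2]$.

$(ii)$ The map $H^\ad\times\fB\to\cX$, $(h,b)\mapsto h\varepsilon(b)$, is \'etale.

$(iii)$ For almost all $w$, and every regular semisimple $t\in G(\cO_w)$ with $\chi(t)=b$, we have $J_b(\cO_w)\subset G^\ad(\cO_w)$.
\end{lemma}

\begin{proof}
$(i)$ The involution $\theta_i$ inverts $t_x$. Its composite with inversion acts on $Z_H(t_x)$ as an element of the Weyl group fixing $t_x$, hence trivially. Two such involutions differ by an element of this torus. That element is a square, so the two are conjugate under the torus.

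$(ii)$ The dimensions agree. The kernel of the differential consists of the $\theta_1$-fixed vectors in the Lie algebra of $J_b$. By $(i)$ and flatness, $\theta_1$ inverts all of $J$.

$(iii)$ Over the regular locus of $G$, the pullback of $J$ is the centralizer scheme. The resulting map to the affine variety $G^\ad$ extends over all of $G$, since the complement has codimension $\geqslant2$ (cf.\ \cite[Lemme 2.1.1]{Ng}). It is defined over $\cO_w$ for almost all $w$.
\end{proof}

Let $\iota_0$ be the involution of $L$ that interchanges the factors, and let $\iota_x$ be conjugation by $(\theta_1,\theta_2)$. A \emph{flag} for $x$ is a pair $F=(P,P')$ of parabolic subgroups of $L$, not both equal to $L$, such that $\iota_0P=P$ and $\iota_xP'=P'$. Let $\fn,\fn'\subset\fl=\operatorname{Lie}L$ be their nilradicals, and define
$$\varphi_F\colon\fn\cap\fn'\longrightarrow\fn^{\iota_0}\oplus\fn'^{\,\iota_x},\qquad y\mapsto(y+\iota_0y,\ y+\iota_xy).$$
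Suppose that $\Delta(\chi(x))\ne0$. A vector negated by both $\iota_0$ and $\iota_x$ centralizes $(t_x,t_x)$, so it is semisimple. Hence $\varphi_F$ is \emph{injective}. We call $F$ \emph{rigid} if $\varphi_F$ is bijective.

The meaning of rigidity is as follows. Let $\mathcal I$ be the variety of triples $(x,P,P')$ in which $P$ runs over the $H$-orbit of the given subgroup, $(x,P')$ runs over the $L$-orbit of the given pair, and $(P,P')$ lies in the closure $\mathcal S$ of the $L$-orbit of $F$. It is proper over $\cX$. It is smooth over a bundle of Schubert varieties with smooth base, so it is normal and equidimensional. For fixed $x$, the cotangent spaces to the varieties of admissible $P$ and $P'$ are $\fn^{\iota_0}$ and $\fn'^{\,\iota_x}$. The conormal space to $\mathcal S$ is $\fn\cap\fn'$. So the cotangent space to the fiber of $\mathcal I\to\cX$ at $F$ is isomorphic to $\operatorname{coker}\varphi_F$. If $F$ is rigid, then it is isolated in its fiber and $\dim\mathcal I=\dim\cX$. In particular, $x$ has only finitely many rigid flags.

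Let $Q^\vee\subset P^\vee$ be the coroot and coweight lattices, so that $J_b[2]=P^\vee/2P^\vee$. Every coroot pairs to $-1$ with some root, and is therefore nonzero in this group. The formula $s_\alpha y-y=-\alpha(y)\alpha^\vee$ and the transitivity of $W$ on the roots now give
\begin{equation}\label{E:module}
J_b[2]^W=0,\ \text{ and every nonzero $W$-submodule of $J_b[2]$ contains all coroots.}
\end{equation}

\begin{lemma}\label{L:stab}
If the stabilizer of a rigid flag in $J_b[2]$ is $W$-stable, then it is trivial.
\end{lemma}

\begin{proof}
Otherwise $P'$ is normalized by the finite group generated by $\iota_x$ and all the $\alpha^\vee(-1)$. This group then normalizes a Levi subgroup of $P'$, and fixes the sum of the coroots of $\fn'$. But it has no nonzero fixed vector in $\fl$: the $\alpha^\vee(-1)$ fix only a Cartan subalgebra, on which $\iota_x$ acts as $-1$. So $P'=L$. Rigidity gives $\fn^{\iota_0}=0$, that is, $P=L$, which is excluded.
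\end{proof}

Let $\mathbf b$ be the generic point of $\fB$. Choose a finite Galois extension of $K(\fB)$, with group $\cG$, that splits $J_{\mathbf b}$ and over which the square roots of $t$ in $J_{\mathbf b}$ and the rigid flags for $\varepsilon(\mathbf b)$ are rational. Let $\fB'$ be the normalization of $\fB$ in this field.

\begin{lemma}\label{L:unram}
Let $\mathfrak o$ be the local ring of a geometric prime divisor of $\fB'$, with inertia group $I$. Let $F$ be a rigid flag for $\varepsilon(\mathbf b)$. If $\varphi_F$ is bijective on the lattices cut out by $\fl(\mathfrak o)$, then $I$ fixes $F$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:basic}$(ii)$, the pullback $\varepsilon^*\mathcal I$ is normal of dimension $r$. By properness, $F$ is an $\mathfrak o$-point of it. The image of the closed point dominates a divisor of $\fB$. So it has codimension $\leqslant1$, and is a smooth point. Hence $\mathcal S$ is smooth at the reduction of $F$, and its conormal space there is the reduction of the lattice in $\fn\cap\fn'$. The hypothesis now says that $\varepsilon^*\mathcal I\to\fB$ is unramified at this point. For $\sigma\in I$, the $\mathfrak o$-points $F$ and $\sigma F$ have the same reduction and the same image in $\fB$. They are therefore equal.
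\end{proof}

Along a divisor of $\fB'$ above $\Delta=0$, inertia acts on $J_{\mathbf b}[2]$ through a reflection $s_\alpha$. The fiber of $J$ at the generic point of this divisor is $\ker\alpha\times\mathbb G_a$, which is connected. Squaring on $J$ is \'etale. This has two consequences. Some square root of $t$ extends to a section of $J$ along the divisor, and is fixed by inertia. Also, the $2^{r-1}$ elements of $J_{\mathbf b}[2]$ that extend along the divisor are exactly those fixed by inertia.

Choose a closed subset $\fB_2\subset\fB$ of codimension $\geqslant2$ such that, over its complement, the following hold. The fibers of $J$ are connected. The branch divisor of $\fB'$ is smooth, and the components of its preimage are disjoint. The rigid flags and their spaces $\fn\cap\fn'$ extend to morphisms from $\fB'$ to Grassmannians. All of these objects, and the sections of $J$ just described, spread out over the integers of $K$ away from finitely many places.

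Let $\Sigma$ be a finite set of places outside $S$ containing those places, the even places, and the places that are bad for $U$ or for Lemma \ref{L:basic}. Let $k$ be an integer, and put $\kappa_0=\kappa/(2[K:\Q])$. Auxiliary sets will be disjoint from $\Sigma$.

\begin{defin}
A point $b\in\cB^*(\cV)$ is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item $w(\Delta(b))\leqslant k$ for $w\in\Sigma$.
\item For $w\notin S\cup\Sigma\cup V$, the reduction of $b$ is not in $\fB_2$. Moreover $w(\Delta(b))\leqslant1$ if $p_w\leqslant X^{\kappa_0}$.
\item The fiber of $\fB'$ over $b$ is the spectrum of a field with Galois group $\cG$. Specialization is a bijection from the generic rigid flags onto those of $\varepsilon(b)$, and it preserves $\dim\fn\cap\fn'$.
\item Every component of the branch divisor meets $b$ transversally at some $w\notin S\cup\Sigma\cup V$.
\end{enumerate}
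\end{defin}

\begin{lemma}\label{L:adm}
Given $c>0$, one can choose $\Sigma$ and $k$ so that, for every $V$ and every window, the inadmissible points of $\cB^*(\cV)$ have density $<c/2$.
\end{lemma}

\begin{proof}
Condition (3) fails only on a thin set. For a given component in (4), a transversal intersection at $w$ has probability $\gg1/q_w$ for a set of places of positive Dirichlet density. So (4) fails with density zero by (\ref{E:equi}). Since $\Delta$ is reduced, (2) fails at a given place with $p_w\leqslant X^{\kappa_0}$ with probability $O(q_w^{-2})$. The sum of these is small if $\Sigma$ is large. We then choose $k$ large to handle (1).

It remains to show that only $o(X)$ points of $\cB$ reduce into $\fB_2$ at a place with $p_w>X^{\kappa_0}$. This is Ekedahl's sieve \cite{Ek}; we recall the argument because our boxes are skew. Let $f_1,f_2$ be coprime polynomials vanishing on $\fB_2$. Choose a lattice vector $e$ of relative size $O(X^{-2\kappa})$ such that the top degree part of $f_1$ has a nonzero value $f(e)$ at $e$, and such that the resultant $R(b)$ in $z$ of the polynomials $f_i(b+ze)$ is not identically zero.

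Only $o(X)$ points have $R(b)=0$. There are $O(1)$ places with $p_w>X^{\kappa_0}$ dividing $f(e)$, and each divides $f_1(b)$ for $o(X)$ points. On a progression $b+\Z e$ with $R(b)\ne0$, any other relevant place divides $R(b)$, which has height $X^{O(1)}$. So there are $O(1)$ such places, and each excludes $O(1)$ classes modulo $p_w$. As $\cB$ is covered by $o(X)$ progressions, the claim follows.
\end{proof}

For admissible $b$, let $\Lambda_b$ be the group of $\lambda\in J_b(K)$ that are bounded at every $w\notin S$ and lie in $J_b(\cO_w)$ for $w\notin S\cup\Sigma\cup V$. It contains $t$, and it has finite index in the group of $S$-units of $T_b^\ad$.

Let $\lambda\in\Lambda_b$. Choose a square root $\mu\in J_b(\bar K)$, and put $c_\sigma=\mu^{-1}\sigma(\mu)\in J_b[2]$. This cocycle becomes trivial in $H^\ad$. Indeed, outside type ${}^2\mathsf A_{2k}$ it is the coboundary of $\mu\in H^\ad(\bar K)$. In that type the same holds over a quadratic extension, which suffices because $H^\ad=\mathrm{PGL}_{2k+1}$. Write $c_\sigma=g^{-1}\sigma(g)$, and put
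$$x_\lambda=g\,\varepsilon(b)\in\cX(K).$$

Let $w\notin S\cup\Sigma\cup V$, and extend $w$ to $\bar K$. The special fiber of $J_b$ is connected, so there is $\tau\in J_b[2]$ such that $\mu\tau$ is integral and unramified at $w$. By Lang's theorem, the local cocycle of $\mu\tau$ is the coboundary of an integral element $k_w$ of $H^\ad$. Then $g\tau k_w^{-1}\in H^\ad(K_w)$. We put
$$O_{\lambda,w}=g\tau k_w^{-1}H^\ad(\cO_w).$$
This coset is trivial for almost all $w$, and $h^{-1}x_\lambda\in\cX(\cO_w)$ for $h\in O_{\lambda,w}$.

\begin{prop}\label{P:flags}
Let $b$ be admissible, let $\lambda\in\Lambda_b\setminus\langle t\rangle\Lambda_b^2$, and let $F$ be a $K$-rational flag for $x_\lambda$. Then there is a place $w\notin S\cup\Sigma\cup V$ with $p_w>X^{\kappa_0}$ at which $\varphi_F$ is not surjective on the lattices cut out by $\Ad(O_{\lambda,w})\fl(\cO_w)$.
\end{prop}

\begin{proof}
Suppose not. Then $F$ is rigid. The flag $F_0=g^{-1}F$ for $\varepsilon(b)$ satisfies $\sigma F_0=c_\sigma F_0$. Its stabilizer in $J_b[2]$ is Galois stable, so it is trivial by (3) and Lemma \ref{L:stab}. Fix a point $b'\in\fB'(\bar K)$ over $b$, and use it to identify generic objects with their specializations. Then $c$ factors through $\cG$. So does the Kummer cocycle $c^t$ of $t$.

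\smallskip
\emph{Step 1. We have $\lambda=t^j\mu_0^2$ with $\mu_0\in J_b(K)$ and $j\in\{0,1\}$.} By (4) and Abhyankar's lemma, the inertia group of every geometric divisor of $\fB'$ is conjugate in $\cG$ to the inertia group of a place outside $S\cup\Sigma\cup V$. At such a place $\lambda$ and $t$ have unramified square roots. So $c$ and $c^t$ are coboundaries on all these inertia groups.

Restrict $c$ to the Galois group of $\bar K(T_H)$. This gives a $W$-equivariant homomorphism unramified along every divisor of $T_H$. It is therefore given by a $W$-map $f\colon Q^\vee/2Q^\vee\to P^\vee/2P^\vee$. For adjacent simple roots $\alpha,\beta$ we have
$$f(\beta^\vee)=s_\beta f(\alpha^\vee)-f(\alpha^\vee)\in\{0,\beta^\vee\}.$$
So $f$ is either zero or the natural map, and the natural map is the restriction of $c^t$.

Hence for some $j\in\{0,1\}$ the restriction of $c-jc^t$ to the geometric Galois group factors through $W$. It is a coboundary on each reflection, so its value at a simple reflection $s_\alpha$ is $e_\alpha\alpha^\vee$ with $e_\alpha\in\{0,1\}$. It is then the coboundary of the coweight $y$ with $\alpha(y)=e_\alpha$ for all simple $\alpha$. By (\ref{E:module}) and the inflation-restriction sequence, $c-jc^t$ is a coboundary on $\cG$. This proves the claim.

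\smallskip
\emph{Step 2. We have $\mu_0\in\Lambda_b$.} Clearly $\mu_0$ is bounded outside $S$. Let $w\notin S\cup\Sigma\cup V$. If $\Delta(b)$ is a unit at $w$, then $J_b$ is a torus over $\cO_w$, and $\mu_0$ is integral. Otherwise $b'$ reduces into a single divisor above $\Delta=0$. Let $I$ be its inertia group. Replacing $\mu$, $g$, $F_0$ by $\mu\tau$, $g\tau$, $\tau F_0$, we may assume that $\mu$ is integral at $w$.

We claim that $c$ is identically trivial on $I$. If $w(\Delta(b))=1$, then $I$ is the inertia group of $w$, and $\mu$ is unramified. If $w(\Delta(b))>1$, then $p_w>X^{\kappa_0}$ by (2). By assumption, $\varphi_{F_0}$ is then bijective at the reduction of $b'$, hence at the generic point of the divisor. So $I$ fixes $F_0$ by Lemma \ref{L:unram}. As $F_0$ has trivial stabilizer, the claim follows.

Choose a square root $u$ of $t$ that extends along the divisor, and write $\mu=\mu_0u^j\tau_0$ with $\tau_0\in J_b[2]$. By the claim, $I$ fixes $\tau_0$. So $\tau_0$ also extends along the divisor. Thus $\mu$, $u$ and $\tau_0$ are all integral at $w$, and so is $\mu_0$.

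We conclude that $\lambda\in\langle t\rangle\Lambda_b^2$, a contradiction.
\end{proof}

\section{Counting pairs of involutions: Proof of Theorem A}

\begin{thm}\label{T:count}
Fix $\Sigma$ and $k$. There is a finite set of places $\Sigma'\supset\Sigma$ with the following property. Let $V$ be an auxiliary set disjoint from $\Sigma'$, with any window. Then the admissible $b$ for which some $\lambda\in\Lambda_b\setminus\langle t\rangle\Lambda_b^2$ is a square in $J_b(K_v)$ for all $v\in V$ have density $\ll(5/6)^{|V|}$.
\end{thm}

We first fix notation from reduction theory \cite[Ch.~V]{PlR}. Let $M$ be a $K$-group with semisimple identity component. Let $A_M^+$ be the closed positive chamber in the identity component of the real points of a maximal $\Q$-split torus of $\mathrm R_{K/\Q}M$, and let $\delta_M$ be the modulus character. There is a compact set $\Omega_M$ with $M(\A)=M(K)A_M^+\Omega_M$, and for $f\geqslant0$
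\begin{equation}\label{E:red}
\int_{M(K)\backslash M(\A)}f\ll\int_{A_M^+}\ \sup_{k\in\Omega_M}f(hk)\ \delta_M(h)^{-1}\,dh .
\end{equation}
The translate by $\Ad(h)$ of a fixed compact subset of the adelic Lie algebra contains $O(\delta_M(h))$ rational points. Also, $\delta_M(h)$ is at least a fixed positive power of the operator norm $\|h\|$ of $\Ad(h)$.

Let $\fD=\prod\fD_w\subset\fl(\A)$ be a product of Euclidean balls and of lattices, with $\fD_w=\fl(\cO_w)$ for almost all $w$. Put $\fD_g=\Ad(g)\fD$. Let $B$ be a Borel $K$-subgroup of $L$ adapted to $A_L^+$, and let $\fu$ be its nilradical. Let $\nu'$ be a $K_{v_0}$-cocharacter of $L$ that is geometrically conjugate to $(\nu,\nu^{-1})$, and put $a'=\nu'(\varpi)^n$. The product of $\max(1,|\alpha(a')|)$ over the roots of $L$ equals $X$. The following estimate is proved in the Appendix.

\begin{prop}\label{P:lattice}
Fix a compact set $\Omega\subset L(\A)$ and numbers $A,\epsilon>0$. For $s,s'\in A_L^+$ of norm $\leqslant X^A$, put
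$$m(\gamma)=\#\big(\fu(K)\cap\Ad(\gamma)\fu(K)\cap\fD_s\cap\fD_{\gamma s'}\big).$$
Then
$$\sum_{\gamma\in L(K)\cap s\Omega a'\Omega s'^{-1}}\frac1{m(\gamma)}\ll X^{1+\epsilon}.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:count}]
Let $N$ be the number of points $b$ in question. For each of them choose $\lambda$, and put $x_b=x_\lambda$. In what follows, $\Omega$ denotes a compact subset of $L(\A)$ that is independent of $V$ and may grow from line to line. We enlarge $\Sigma'$ so that all the fixed compact sets below are integral outside $S\cup\Sigma'$.

\smallskip
\emph{Step 1. Local conditions.} We define $O_b=\prod O_{b,w}\subset H^\ad(\A)$. For $w\notin S\cup\Sigma\cup V$ put $O_{b,w}=O_{\lambda,w}$.

Let $v\in V$. Since $\lambda$ is a square at $v$, we have $x_b=g_v\varepsilon(b)$ with $g_v\in H^\ad(K_v)$. Put $O_{b,v}=g_vJ_b[2](K_v)H^\ad(\cO_v)$. The torus $J_b$ is split over $K_v$. The element $t_{\varepsilon(b)}$ reduces to a regular unipotent element, whose centralizer in $H^\ad$ has no involutions. So $O_{b,v}$ consists of $2^r$ distinct cosets of $H^\ad(\cO_v)$. For $h\in O_{b,v}$ we have
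$$h^{-1}x_b\in\cC_v:=H^\ad(\cO_v)\,\varepsilon(\cV_v).$$

At the other places we use the following remark. The points of $\cX(K_w)$ over a compact subset of $\{\Delta\ne0\}$ are $H^\ad(K_w)$-conjugate into a compact set. Indeed, $\chi$ is smooth there, and the orbits in a fiber are classified by a subset of the finite group $H^1(K_w,J_b[2])$, which is locally constant in $b$. This applies directly at $w\in(S\cup\Sigma)\setminus\{v_0\}$.

At $v_0$, the torus $\{(y,y^{-1})\mid y\in Z_H(t_{x_b})\}$ is isomorphic to $T_{v_0}$, and its element $(y,y^{-1})$ multiplies $t_{x_b}$ by $y^4$. Applying the element that corresponds to $\nu(\varpi)^{-n}$ moves $x_b$ to a point over $\chi(\omega_{v_0})$. Once that point is conjugated into a compact set, the cocharacter corresponding to $\nu$ lies in a compact set of $L(K_{v_0})$-conjugates of $\nu'$. For $w\in S\cup\Sigma$, we let $O_{b,w}$ be the conjugating element just found times a fixed compact neighborhood of $1$.

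Call a pair $(h,x)\in H^\ad(\A)\times\cX(K)$ \emph{marked} if it is an $H^\ad(K)$-translate of a pair in some $O_b\times\{x_b\}$. Distinct $b$ give distinct orbits, and the stabilizers have order $\leqslant2^r$. Hence
\begin{equation}\label{E:unfold}
2^{r|V|}N\ll\int_{H^\ad(K)\backslash H^\ad(\A)}\#\{x\mid(h,x)\text{ is marked}\}\,dh .
\end{equation}
If $(hk,x)$ is marked for some $k\in\Omega_{H^\ad}$, then $h^{-1}x\in\Omega a'\cC$, where $\cC\subset\cX(\A)$ is a compact set independent of $V$. In addition, $h^{-1}x\in\cC_v$ at each $v\in V$.

\smallskip
\emph{Step 2. Passage to $L$.} The rational points that are $L(\A)$-conjugate into $\cC$ form finitely many $L(K)$-orbits \cite{BS}. Let $x_j$ be representatives, and $M_j$ their stabilizers. By Lang's theorem we may assume that $\cC\cap L(\A)x_j\subset\Omega x_j$. So a point $x$ as above has the form $\gamma x_j$ with $\gamma\in L(K)$, and the set of $y\in M_j(\A)$ with $h^{-1}\gamma y\in\Omega a'\Omega$ has measure $\gg1$. Apply (\ref{E:red}) to $H^\ad$ and to $M_j$. The right side of (\ref{E:unfold}) is then
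\begin{equation}\label{E:double}
\ll\sum_j\int_{A_H^+}\int_{A_{M_j}^+}\frac{N_j(h,h')}{\delta_H(h)\,\delta_{M_j}(h')}\,dh'\,dh .
\end{equation}
Here $N_j(h,h')$ counts the $\gamma\in L(K)\cap h\Omega a'\Omega h'^{-1}$ such that $(hk,\gamma x_j)$ is marked for some $k\in\Omega_{H^\ad}$. Put $\mathsf h=\max(\|h\|,\|h'\|)$.

\smallskip
\emph{Step 3. The range $\mathsf h\leqslant X^{\kappa_1}$.} For $v\in V$, the elements $\gamma$ lie in
$$\mathcal Y_v=\{\gamma\in L(\cO_v)\mid\gamma x_j\in\cC_v\}.$$
The canonical measure of $\cC_v$ in $\cX(\cO_v)$ is at most $\vol(\cV_v)$. The orbit map is smooth, and $M_j$ has $|Z|$ components. So $\mathcal Y_v$ has Haar measure $\leqslant1.1\,|Z|\vol(\cV_v)$ if $q_v$ is large.

We count by mixing, as in \cite{EM}. Periodize the characteristic functions of fixed neighborhoods of $h\Omega$ and $h'\Omega$ that are invariant under a maximal compact subgroup at infinity. At $V$ use $\prod\mathcal Y_v$ for the first function, and for the second a small open subgroup $U'$ under which $\prod\mathcal Y_v$ is invariant. Each $\gamma$ contributes $\gg X^{-1}\vol(U')$ to the matrix coefficient of these two functions at $a'$. Their $L^2$-norms are $\ll\mathsf h^{O(1)}$. By the automorphic bound of Gorodnik, Maucourant and Oh \cite[\S1]{GMO}, such a coefficient differs from the product of the integrals by at most $O_{\cV}(X^{-\kappa'})$ times the product of the $L^2$-norms, where $\kappa'>0$. (If $L$ has two $K$-factors, we apply the bound to each of them.) Therefore
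$$N_j(h,h')\ll(1.1\,|Z|)^{|V|}X\vol(\cV)+O_{\cV}\big(X^{1-\kappa'}\mathsf h^{O(1)}\big).$$
For small $\kappa_1>0$, this range contributes $\ll(1.1\,|Z|)^{|V|}X\vol(\cV)$ to (\ref{E:double}).

\smallskip
\emph{Step 4. The range $\mathsf h>X^{\kappa_1}$.} Write $h\in g_1s\Omega_L$ and $h'\in g_2s'\Omega_L$, with $g_1,g_2\in L(K)$ and $s,s'\in A_L^+$. The largest value of a simple root on $s$ or $s'$ lies between two fixed positive powers of $\mathsf h$.

Fix a large constant $R$. Call $Y$ a \emph{gap} if no simple root takes a value in $(Y^{1/R},Y]$ on $s$ or $s'$. Starting from any $Y$, we reach a gap after taking $R$-th roots a bounded number of times. Given a gap, let $P$ be the $g_1$-conjugate of the standard parabolic subgroup whose nilradical involves exactly the simple roots with $\alpha(s)>Y$. Define $P'$ in the same way from $s'$, conjugating by $\gamma g_2$.

Measure vectors of $\fl(K)$ by $\fD_h$, allowing bounded denominators. The space $\fn(K)$ is spanned over $\Q$ by vectors of size $O(1/Y)$, and it contains every vector of size $\leqslant Y^{-1/2}$. The involution $\iota_0$ fixes $h$, so it distorts $\fD_h$ by a bounded amount. Hence it preserves $P$ when $Y$ is large. For the same reason, $\iota_x$ preserves $P'$, where $x=\gamma x_j$.

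We first show that $\mathsf h\leqslant X^{O(1)}$ whenever $N_j(h,h')\ne0$. Both involutions distort both $\fD_h$ and $\fD_{\gamma h'}$ by at most $X^{O(1)}$. If $\mathsf h$ exceeded a large power of $X$, a large gap would thus give a proper parabolic subgroup stable under both. It would have the form $Q\times Q$ with $\theta_iQ=Q$. Then $Q$ contains $t_x$, hence also $Z_H(t_x)$. By Lemma \ref{L:basic}$(i)$, $\theta_1Q$ is opposite to $Q$, which is impossible.

Now choose a gap $Y$ with $X^{\kappa_2}\leqslant Y\leqslant X^{\kappa_0}$ for which $P$ or $P'$ is proper. Here $\kappa_2>0$ depends only on $\kappa_0$, $\kappa_1$, $R$ and $L$. For each $\gamma$ counted by $N_j(h,h')$, the pair $F=(P,P')$ is a $K$-rational flag for $x$. Let $\mathcal E$ be the set of rational points of $\fn\cap\fn'$ in fixed enlargements of $\fD_h$ and $\fD_{\gamma h'}$. The Levi factors of $P$ and $P'$ account for at most $Y^{O(1/R)}$ cosets, so
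$$m(g_1^{-1}\gamma g_2)\ll Y^{O(1/R)}\,|\mathcal E| .$$

The map $\varphi_F$ injects $\mathcal E$ into a bounded part of the lattice $\mathfrak L\subset\fn^{\iota_0}(K)\oplus\fn'^{\,\iota_x}(K)$ defined by the finite parts of enlargements of $\fD_h$ and $\fD_{\gamma h'}$. The two summands lie in the Lie algebras of $H$ and of $\gamma M_j\gamma^{-1}$. So any bounded part of $\mathfrak L$ has $O(\delta_H(h)\delta_{M_j}(h'))$ points. Moreover, $\mathfrak L$ has a $\Z$-basis of vectors of size $O(1/Y)$.

Since $(hk,x)$ is marked, Proposition \ref{P:flags} shows that $\varphi_F(\mathcal E)$ lies in the kernel of a surjection from $\mathfrak L$ onto a residue field of characteristic $p_w>Y$. Let $e$ be a basis vector outside this kernel. The sets $\varphi_F(\mathcal E)+ie$, for integers $0\leqslant i<Y$, are disjoint and remain bounded. For large $R$ we conclude that
$$m(g_1^{-1}\gamma g_2)\ll Y^{-1/2}\,\delta_H(h)\,\delta_{M_j}(h').$$
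By Proposition \ref{P:lattice}, the integrand in (\ref{E:double}) is $\ll X^{1+\epsilon-\kappa_2/2}$. The domain of integration has measure $(\log X)^{O(1)}$. So this range contributes $o(X)$.

\smallskip
Altogether $N\ll(1.1\,|Z|/2^r)^{|V|}X\vol(\cV)$. For simply laced groups of rank $r\geqslant2$ we have $|Z|/2^r\leqslant3/4$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Propositions \ref{P:A1} and \ref{P:laced}, we may assume that $G$ is simply laced and $r\geqslant2$. Suppose that $C$ is not central. Take $c$ from Theorem \ref{T:crit}, then $\Sigma$ and $k$ from Lemma \ref{L:adm}, and then $\Sigma'$ from Theorem \ref{T:count}.

For $w\in\Sigma$, the elements $t\in U_w$ with $w(\Delta(\chi(t)))\leqslant k$ form a compact set of regular semisimple elements. So there is an integer $e$ such that, for all such $w$ and $t$, the $e$-th power of every bounded element of $Z_G(t)(K_w)$ lies in $U_w$. By Lemma \ref{L:char}, choose an auxiliary set $V\subset\cN\setminus\Sigma'$ with $q_v\equiv1\pmod{2e|Z|}$ for $v\in V$. Take $V$ so large that the density in Theorem \ref{T:count} is $<c/2$.

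For the window of Theorem \ref{T:crit} and large $n$, there is then a $V$-narrow $t\in\Gamma\cap\cU$ such that $b=\chi(t)$ is admissible and is not among the points counted in Theorem \ref{T:count}.

The group $\Lambda_b$ has rank $\rk_SG\geqslant2$. So there is $\lambda\in\Lambda_b\setminus\langle t\rangle\Lambda_b^2$. The element $\lambda^{|Z|}$ is the image of some $\tilde\lambda\in Z_G(t)(K)$. By Lemma \ref{L:basic}$(iii)$, $\tilde\lambda\in U_w$ for $w\notin S\cup\Sigma\cup V$. The same holds at $v\in V$, where $Z_G(t)$ is a split $\cO_v$-torus. Hence $\tilde\lambda^e\in\Gamma$.

Since $t$ is narrow, $\lambda^{e|Z|}$ has trivial $2$-part in the maximal compact subgroup $(\cO_v^\times)^r$ of $J_b(K_v)$, for each $v\in V$. By the congruence imposed on $q_v$, the element $\lambda$ is a square in $J_b(K_v)$ for each $v\in V$. This contradicts the choice of $b$.
\end{proof}

\section*{Appendix: Proof of Proposition \ref{P:lattice}}

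It suffices to treat one Bruhat cell $\cZ=B\dot\sigma B$, with $\dot\sigma\in L(K)$. The cell is a principal homogeneous space under $Q=B\times N_\sigma$, acting by left and right multiplication, where $N_\sigma$ is a $K$-subgroup of the unipotent radical of $B$. Let $\eta$ be a $Q$-invariant gauge form on $\cZ$.

Identify the tangent spaces of $L$ with $\fl$ by right translation. For $z\in\cZ(K_w)$ put
$$E_w(z)=\Ad(s)\fD_w+\Ad(zs')\fD_w,\qquad\rho_w(z)=|\eta|_w\big(T_z\cZ\cap E_w(z)\big),$$
and write $E=\prod E_w$ and $\rho=\prod\rho_w$. Let $\mathcal D=\prod\mathcal D_w=s\Omega a'\Omega s'^{-1}$. Let $S_1\supset S$ be a fixed finite set of places outside which all the data have good reduction and $\mathcal D_w=L(\cO_w)$.

\smallskip
\emph{Step 1. Comparison of weights.} Let $\gamma\in\cZ(K)\cap\mathcal D$. The body $E(\gamma)$ has adelic volume $\asymp\vol(\fD+\Ad(a')\fD)\asymp X$. Its polar for the Killing form is comparable to $\fD_s\cap\fD_{\gamma s'}$. The orthogonal complement of $T_\gamma\cZ$ is $\mathfrak m=\fu\cap\Ad(\gamma)\fu$.

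Up to constants, the volume of a symmetric convex body is the product of the volumes of a central section and of the complementary projection. The volume of the projection is comparable to the reciprocal of the volume of its polar. Therefore
$$\rho(\gamma)\asymp X\cdot\vol\big(\mathfrak m(\A)\cap\fD_s\cap\fD_{\gamma s'}\big)\ll X\,m(\gamma),$$
where the volume is the Tamagawa volume and the last step is Blichfeldt's principle. It remains to prove that $\sum_\gamma1/\rho(\gamma)\ll X^\epsilon$.

\smallskip
\emph{Step 2. Thickening.} Let $y$ be a highest weight vector in a $K$-representation of $L$ with regular highest weight, and let $f(z)$ be the coefficient of $\dot\sigma y$ in $zy$. On the closure $\overline{\cZ}$, the function $f$ is semi-invariant under $Q$ and vanishes exactly on $\overline{\cZ}\setminus\cZ$. By the product formula, $\prod_{w\notin S_1}|f(\gamma)|_w\geqslant X^{-O(1)}$ for $\gamma\in\cZ(K)\cap\mathcal D$. Since $\epsilon$ is arbitrary, it suffices to bound by a constant the sum over these $\gamma$ of
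$$\Phi(\gamma)=\rho(\gamma)^{-1}\prod_{w\notin S_1}|f(\gamma)|_w^\epsilon .$$

Let $\mathcal W\subset Q(\A)$ be a fixed compact neighborhood of $1$, equal to $Q(\cO_w)$ outside $S_1$. Since $s$ and $s'$ are dominant, conjugation by their inverses keeps $\mathcal W$ bounded. So $\mathcal W$ changes $\Phi$ by a bounded factor, and maps $\mathcal D$ into a set of the same form with a larger $\Omega$. We keep the name $\mathcal D$ for that set. The sets $\mathcal W\gamma$ overlap with bounded multiplicity. They all have the same measure, by the product formula. Hence
$$\sum_\gamma\Phi(\gamma)\ll\prod_{w\in S_1}\int_{\cZ\cap\mathcal D_w}\frac{|\eta|_w}{\rho_w}\ \cdot\prod_{w\notin S_1}\frac1{|\eta|_w(\cZ(\cO_w))}\int_{\cZ\cap L(\cO_w)}|f|_w^\epsilon\,\frac{|\eta|_w}{\rho_w}.$$

\smallskip
\emph{Step 3. The local integrals.} We use the following fact. Over a local field, a $d$-dimensional subvariety of bounded degree in affine space meets a ball in a set whose $d$-dimensional volume is at most a constant times that of a $d$-dimensional ball of the same radius. Indeed, at each smooth point some coordinate projection has Jacobian bounded below, and the fibers of a projection have a bounded number of isolated points.

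Let $w\notin S_1$ and $d=\dim\cZ$. Then $|\eta|_w/\rho_w$ is the volume induced from $L(\cO_w)$, and it agrees with $|\eta|_w$ on $\cZ(\cO_w)$. The rest of the domain lies in the $O(q_w^{d-1})$ residue discs over $\overline{\cZ}\setminus\cZ$. It therefore has volume $O(1/q_w)$, and $|f|_w\leqslant1/q_w$ on it. The local factor is thus $1+O(q_w^{-1-\epsilon})$, and the infinite product converges.

Let $w\in S_1$. Translating by $s$ and $s'$, we replace $\cZ$ by a subvariety of the same degree, $\mathcal D_w$ by $\Omega_wa'\Omega_w$, and $E_w(z)$ by $\fD_w+\Ad(z)\fD_w$. For $w\ne v_0$ the integral is now bounded by the fact above.

For $w=v_0$ we apply (\ref{E:chart}) to $L$ and $a'$. It shows that $\Omega_wa'\Omega_w$ is covered by boundedly many algebraic charts
$$(u^-,g,u^+)\mapsto k\,u^-a'g\,u^+k',$$
each defined on a fixed compact set, with $g$ in the centralizer of $\nu'$. The differential of a chart carries a fixed ball to a body comparable to $\fD_w+\Ad(z)\fD_w$. So in each chart our integral is comparable to the ordinary volume of a subvariety of bounded degree inside a fixed compact set. This volume is bounded, which completes the proof. \hfill$\Box$

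\end{document}
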